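# The arboreal gas is local

Claude

*Autonomous unpublished manuscript*

**Abstract.** Easo, and independently Ray and Xiao, constructed the infinite-volume arboreal gas on wired regular trees. They showed that its infinite trees are one-ended and that its finite trees remain critical throughout the supercritical phase. We prove that the arboreal gas converges along every Benjamini–Schramm convergent sequence of bounded-degree graphs, at every fugacity, and that the limit depends only on the limit graph. Its infinite trees are always one-ended, and whenever they exist the finite trees have infinite mean size. The convergence theorem also holds for the random-cluster model with $q\le 1$. We deduce uniqueness of the translation-invariant Gibbs measure on $\mathbb Z^d$, convergence of the exponential growth rate of the number of forests, and the density of the giant tree on expanders. We also extend Easo's explicit description to all locally finite trees.

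## 1. Introduction

Let $G=(V,E)$ be a finite multigraph and $A\subseteq E$. The edges of $A$ are *open*, the components of $(V,A)$ are *clusters*, and the size $|K|$ of a cluster is its number of vertices. Write $K_v$ or $K_v(A)$ for the cluster of $v$, and $\operatorname{cyc}(A)=|A|-\operatorname{rank}(A)$ for the cycle rank. Fix $\beta>0$ and $q\in[0,1]$, and put
$$\mu_G(A)=Z_G^{-1}\,\beta^{|A|}q^{\operatorname{cyc}(A)},\qquad 0^0=1 .$$
For $q=0$ this is the **arboreal gas**. For $q>0$ it is the random-cluster model with edge parameter $q\beta/(1+q\beta)$. If $\mu_G(A)>0$ and $e\notin A$, then
$$\frac{\mu_G(A+e)}{\mu_G(A)}=\begin{cases}\beta&\text{if $e$ joins distinct clusters of }A,\\ q\beta&\text{otherwise.}\end{cases}\tag{1}$$

### Previous results

The usual route to an infinite-volume limit would be negative correlation of edges, which remains a conjecture (see [ÇR]). To my knowledge, the best results without it are the following.

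* **Regular trees.** Easo [E] and Ray–Xiao [RX] proved that the wired limit of the arboreal gas on the $k$-regular tree exists. It is Bernoulli percolation for $\beta\le1/(k-2)$. For larger $\beta$ it is critical percolation together with one-ended paths. Park [P] treats $0<q<1$ on wired regular trees, including uniqueness.
* **Lattices.** The arboreal gas has no infinite trees on $\mathbb Z^2$ [BCHS], and has them for $d\ge3$ and large $\beta$ [BCH]. Halberstam and Hutchcroft [HH] proved that translation-invariant Gibbs measures on $\mathbb Z^d$ have one-ended infinite trees, and at most one if $d\le4$. These results concern subsequential limits, and [HH] leave open whether there is more than one Gibbs measure.
* **Locally convergent sequences.** The uniform spanning tree and its entropy are local [L3, AL]. Bencs and Csikvári [BC] proved convergence of the growth rate of the Tutte polynomial for $x\ge1$, $0\le y\le1$ on regular graphs with few short cycles. This includes the number of forests.

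### New results

In Theorems 1–4, graphs are simple and have degrees at most $D$.

Let $G_n=(V_n,E_n)$ be finite graphs with $|V_n|\to\infty$, and let $o_n$ be a uniform vertex. We write $G_n\to(G,o)$ if, for every $r$, the rooted ball $B_r(o_n)$ converges in law to the ball $B_r(o)$ of a random connected rooted graph $(G,o)$. Possible limits include all amenable transitive graphs and all Cayley graphs of sofic groups.

We can then couple $o_n$ with $(G,o)$ so that the balls of some radius $r_n$ are isomorphic, with $r_n\to\infty$ in probability. Fix any such coupling and isomorphisms, and use them to identify the balls. Let $\|\cdot\|_\ell$ be the total variation distance between marginals on the edges of the $\ell$-ball about the root. A function $f(G,v,A)$ is *local* if, for some $\ell$, it depends only on the isomorphism type of the rooted ball $B_\ell(v)$ with its open edges.

**Theorem 1 (locality).** *Let $\beta>0$, $q\in[0,1]$ and $G_n\to(G,o)$. For almost every $G$ there is a probability measure $\mathbb W_G$ on subsets of $E(G)$ such that*
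$$\mathbb E\,\|\mu_{G_n}-\mathbb W_G\|_\ell\to0\qquad\text{for every }\ell .$$
*The map $G\mapsto\mathbb W_G$ commutes with isomorphisms and depends neither on the root nor on the sequence. Let $A_n\sim\mu_{G_n}$ and, given $G$, let $\omega\sim\mathbb W_G$.*

*(a) For every local $f$, $|V_n|^{-1}\sum_v f(G_n,v,A_n)\to\mathbb E f(G,o,\omega)$ in probability. The limit is Lipschitz in $\beta$.*

*(b) If $x,y\ge1$ and $(x-1)(y-1)\le1$, then $|V_n|^{-1}\log\operatorname{Tutte}_{G_n}(x,y)$ converges to a limit depending only on the law of $(G,o)$. The point $(2,1)$ counts forests.*

Theorem 1 comes from an approximation that is uniform over finite graphs. A *local rule* puts i.i.d. labels on the edges, and decides the state of each edge by a fixed isomorphism-invariant measurable function of its labelled neighbourhood of fixed radius. Let $d_W(\nu,\mu)$ be the minimum of $\mathbb E|A\triangle A'|$ over couplings of $A\sim\nu$ and $A'\sim\mu$.

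**Theorem 2 (local sampling).** *For all $D,\beta,q$ and $\varepsilon>0$ there is a local rule whose output law $\nu_G$ satisfies $d_W(\nu_G,\mu_G)\le\varepsilon|V|$ for every finite graph $G$ with degrees at most $D$.*

For a finite vertex set $\Lambda$ in an infinite graph, let $\partial\Lambda$ be the set of its vertices with a neighbour outside. For a partition $\xi$ of $\partial\Lambda$, let $\mu_\Lambda^\xi$ be the measure on $G[\Lambda]$ with each class of $\xi$ identified to a point. Call $\nu$ a *Gibbs measure* if its marginal on every $G[\Lambda]$ is a mixture of the $\mu^\xi_\Lambda$. This includes all subsequential limits with arbitrary, possibly random, boundary conditions.

**Theorem 3 (uniqueness).** *Let $G$ be infinite, connected and amenable, and let $\Gamma$ be a transitive group of automorphisms. For all $\beta>0$ and $q\in[0,1]$, $\mathbb W_G$ is the only $\Gamma$-invariant Gibbs measure. In particular, $\mathbb Z^d$ has exactly one translation-invariant Gibbs measure, and the measures on the tori $(\mathbb Z/n\mathbb Z)^d$ converge to it.*

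The next theorem shows that the limit is always wired, and that the qualitative picture of [E, RX] holds in general.

**Theorem 4 (structure).** *In the setting of Theorem 1, let $\theta=\mathbb P(|K_o(\omega)|=\infty)$.*

*(a) Almost surely, for every edge $e$, the conditional odds that $e\in\omega$ given $\omega\setminus e$ are $\beta$ if the endpoints of $e$ lie in distinct clusters of $\omega\setminus e$, at least one of them finite. Otherwise the odds are $q\beta$.*

*(b) If $q=0$, then $\omega$ is a forest whose infinite trees are one-ended, and*
$$\mathbb P(m\le|K_o|<\infty)\ge\frac{\theta}{\beta D^2m}\qquad(m\ge1).$$
*Thus $\mathbb E[|K_o|;|K_o|<\infty]=\infty$ whenever $\theta>0$.*

*(c) Let $\iota>0$. If almost surely every finite $S\subseteq V(G)$ has at least $\iota|S|$ boundary edges, then $\theta\ge1-2/(\beta\iota)$.*

*(d) Suppose the $G_n$ are expanders: for some $\iota>0$, every $S$ with $|S|\le|V_n|/2$ has at least $\iota|S|$ boundary edges. Then the sizes $C_1\ge C_2$ of the two largest clusters of $A_n$ satisfy $C_1/|V_n|\to\theta$ and $C_2/|V_n|\to0$ in probability.*

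Our last theorem contains the main theorem of [E]. Put
$$p=\frac\beta{1+\beta},\qquad g(c)=\frac{\beta c}{1+\beta+c}=\frac{pc}{1+(1-p)c},\qquad g(\infty)=\beta .$$
In a rooted tree, $w\leftarrow v$ means that $w$ is a child of $v$.

**Theorem 5 (all trees).** *Let $T$ be any locally finite tree, rooted at $o$.*

*(a) For $q\in[0,1]$, the wired measures along any exhaustion by finite connected sets converge to a limit $\mu_T^{\rm w}$ independent of the exhaustion. If the limit $G$ in Theorem 1 is almost surely a tree, then $\mathbb W_G=\mu_G^{\rm w}$ almost surely.*

*(b) Let $q=0$, and let $(c_v)$ be the largest nonnegative solution of $c_v=\sum_{w\leftarrow v}g(c_w)$. Make the following independent choices.*

* *Put the edge from each $w\neq o$ to its parent in $\omega_0$ with probability $p_w=\beta/(1+\beta+c_w)$.*
* *Mark each $v$ with probability $c_v/(1+c_v)$.*
* *If $c_v>0$, choose a child $s(v)$, equal to $w$ with probability $g(c_w)/c_v$. Let $\gamma(v)$ be the ray $v,s(v),s(s(v)),\dots$*

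*Let $U$ be the set of marked vertices $v$ such that $v=o$ or the parent edge of $v$ is not in $\omega_0$. Then $\omega=\omega_0\cup\bigcup_{v\in U}\gamma(v)$ has law $\mu^{\rm w}_T$.*

*(c) In (b), $\omega_0$ has no infinite cluster and every infinite tree of $\omega$ is one-ended, almost surely. If Bernoulli$(p)$ percolation on $T$ has no infinite cluster, then $c\equiv0$ and $\omega$ is that percolation. Otherwise $\mathbb P(|K_o|=\infty)=c_o/(1+c_o)>0$. In this second case, if $T$ has bounded degree, $\omega_0$ is exactly critical: the parameters $(tp_w)$ percolate for every $t\in(1,1/p]$.*

By Lyons' formula $p_c(T)=1/\operatorname{br}(T)$ [L1], the threshold is $\beta_c=1/(\operatorname{br}(T)-1)$, where $\operatorname{br}$ is the branching number.

On the $k$-regular tree with $k\ge3$, we have $c_v=((k-2)\beta-1)_+$ for $v\ne o$ and $c_o=kc_v/(k-1)$. So $p_w=1/(k-1)$ above the threshold, and we recover Easo's procedure. Random $k$-regular graphs converge locally to this tree and are expanders with high probability [B]. Hence their arboreal gas converges locally to Easo's measure. For $\beta>1/(k-2)$ it has a unique giant tree, of asymptotic density
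$$\frac{\beta k(k-2)-k}{\beta k(k-2)-1}.$$

**Scope.** We do not prove negative correlation, or uniqueness among non-invariant Gibbs measures. Convergence at a fixed vertex along arbitrary wired exhaustions is proved only for trees.

**Method.** The odds (1) depend on long-range connectivity. A weak external field makes them uniformly close to local functions, at a small cost in entropy. Log-concavity then shows that a local birth-and-death dynamics, run for a bounded time, reaches a small relative entropy per vertex on every graph.

## 2. Entropy and transport

The one deep input is the following theorem of Brändén and Huh [BH, Theorems 4.10 and 2.30].

> For every matroid on a finite set $E$ and every $0<q\le1$, the polynomial $\sum_{A\subseteq E}q^{-\operatorname{rank}(A)}x_0^{|E|-|A|}\prod_{e\in A}x_e$ is Lorentzian. Consequently it, and each of its nonzero iterated partial derivatives, is log-concave on the positive orthant.

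Write $x^A=\prod_{e\in A}x_e$. Set $x_0=1$ and replace $x_e$ by $qx_e$. Then $\sum_Aq^{\operatorname{cyc}(A)}x^A$ and its nonzero partial derivatives are log-concave. Letting $q\downarrow0$ gives the same for $q=0$.

Call a probability measure $\mu$ on $2^E$ *admissible* if:

1. its support $\Omega$ is closed under taking subsets;
2. $\rho(A,e):=\mu(A+e)/\mu(A)\le\beta$ for $A\in\Omega$ and $e\notin A$;
3. for each $S\in\Omega$, the polynomial $\sum_{B\subseteq E\setminus S}\mu(S\cup B)z^B$ is log-concave on the positive orthant.

Thus $\mu_G$ is admissible. By property 2, any $m$ given edges are all closed with probability at least $(1+\beta)^{-m}$.

Write $\mathrm{KL}$ for relative entropy and $\Psi(a,b)=a\log(a/b)-a+b\ge0$. Sums over $(A,e)$ range over pairs with $e\notin A$ and $A+e\in\Omega$. Define
$$I(\nu\|\mu)=\sum_{(A,e)}\nu(A)\,\Psi\!\left(\frac{\nu(A+e)}{\nu(A)},\frac{\mu(A+e)}{\mu(A)}\right).$$

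Modified log-Sobolev inequalities for these measures are known [CGM, CCCYZ]. We prove the form we need, using entropic independence [AJKPV] and thinning, as in the localization schemes of [CE].

**Lemma 6.** *If $\mu$ is admissible and $\nu$ has the same support, then $\mathrm{KL}(\nu\|\mu)\le I(\nu\|\mu)$.*

*Proof.* First let $\alpha,\alpha'$ be laws of random sets with the same support and with one-point marginals $m_e,m'_e$. Suppose that $\mathbb E_\alpha z^B$ is log-concave in $z$. The tangent plane at $z=\mathbf 1$ gives $\log\mathbb E_\alpha z^B\le\sum_em_e(z_e-1)$. The variational formula for entropy gives
$$\mathrm{KL}(\alpha'\|\alpha)\ge\sum_em_e'\log z_e-\log\mathbb E_\alpha z^B.$$
Choosing $z_e=m'_e/m_e$ whenever $m_e>0$, we obtain
$$\mathrm{KL}(\alpha'\|\alpha)\ge\sum_{e:\,m_e>0}\Psi(m'_e,m_e).\tag{2}$$

For $t\in(0,1]$, let $S$ be obtained from $A$ by keeping each element independently with probability $t$. Let $\nu^t,\mu^t$ be the laws of $S$ when $A$ has law $\nu,\mu$. Both have support $\Omega$. Put $f=\nu^t/\mu^t$ and $\Phi(t)=\mathrm{KL}(\nu^t\|\mu^t)$. The function $\Phi$ is smooth on $(0,1]$. Also $\Phi(0+)=0$, since $f\le\max\nu/\mu$ and both laws tend to $\delta_\varnothing$.

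Differentiating $\nu^t(S)=\sum_{A\supseteq S}\nu(A)t^{|S|}(1-t)^{|A\setminus S|}$ shows that, for every function $F$,
$$\sum_S\dot\nu^t(S)F(S)=\frac1t\sum_{(S,e)}\nu^t(S+e)\,[F(S+e)-F(S)].$$
The same holds for $\mu^t$. Hence
$$\Phi'(t)=\sum_S\big(\dot\nu^t\log f-\dot\mu^tf\big)(S)=\frac1t\sum_{(S,e)}\mu^t(S+e)\Psi\big(f(S+e),f(S)\big)=\frac{I(\nu^t\|\mu^t)}t .$$

Let $t<1$. Under $\mu$, the conditional law of $B=A\setminus S$ given $S$ is proportional to $\mu(S\cup B)(1-t)^{|B|}$, so its generating polynomial is log-concave. Its marginal at $e$ is $\frac{1-t}t\,\mu^t(S+e)/\mu^t(S)$, and the analogous formula holds under $\nu$. By the chain rule, $\Phi(1)-\Phi(t)$ is the $\nu^t$-average of the relative entropies of these conditional laws. So (2) and the homogeneity of $\Psi$ give
$$\Phi(1)-\Phi(t)\ge\frac{1-t}tI(\nu^t\|\mu^t)=(1-t)\Phi'(t).$$
Therefore $(\Phi(1)-\Phi(t))/(1-t)$ is nondecreasing. Its limits at $0$ and $1$ are $\mathrm{KL}(\nu\|\mu)$ and $I(\nu\|\mu)$. ∎

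The next lemma is the Herbst and Bobkov–Götze argument [BG]. Lipschitz constants refer to Hamming distance.

**Lemma 7.** *Let $\mu$ be admissible. Every $1$-Lipschitz $F$ has $\operatorname{Var}_\mu F\le2\beta|E|$. For every $\nu$ supported in $\Omega$ and every $s\in(0,1]$,*
$$d_W(\nu,\mu)\le s^{-1}\mathrm{KL}(\nu\|\mu)+s\beta|E|.$$

*Proof.* Let $\mathcal L(s)=\log\mathbb E_\mu e^{s(F-\mathbb E_\mu F)}$. For $|x|\le1$ we have $\Psi(e^x,1)=x^2\int_0^1ue^{ux}\,du\le x^2$. Apply Lemma 6 to the measure proportional to $e^{sF}\mu$. This gives $s\mathcal L'(s)-\mathcal L(s)\le\beta|E|s^2$, that is, $(\mathcal L(s)/s)'\le\beta|E|$. Hence $\mathcal L(s)\le\beta|E|s^2$ on $(0,1]$.

Letting $s\downarrow0$ gives the variance bound. The transport bound follows from $s(\mathbb E_\nu F-\mathbb E_\mu F)\le\mathrm{KL}(\nu\|\mu)+\mathcal L(s)$ and Kantorovich duality. ∎

In particular, for a graph with degrees at most $D$ and $0<\varepsilon\le1$,
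$$\mathrm{KL}(\nu\|\mu_G)\le\varepsilon^2|V|\quad\Longrightarrow\quad d_W(\nu,\mu_G)\le(1+\beta D)\varepsilon|V|.\tag{3}$$

## 3. Proof of Theorem 2

**Step 1: a ghost field.** Let $h\in(0,1]$. Form $\widehat G$ by joining every vertex to a new vertex $\mathfrak g$. Give these ghost edges weight $h$ and the other edges weight $\beta$. Sample $\widehat A$ with probability proportional to $q^{\operatorname{cyc}(\widehat A)}$ times the product of its edge weights. Let $\mu^h=\mu_G^h$ be the law of $\widehat A\cap E$.

Adding $j\ge1$ ghost edges at one cluster raises the cycle rank by $j-1$. Therefore
$$\mu^h(A)\propto\mu_G(A)\prod_{K}w(|K|),\qquad w(a)=1+\sum_{j=1}^a\binom ajh^jq^{j-1},$$
where the product is over clusters of $A$. Given $\widehat A\cap E$, a cluster of size $a$ has no open ghost edge with probability $1/w(a)$. Since $1+ha\le w(a)\le e^{ha}$,
$$\mu^h(A)\le e^{h|V|}\mu_G(A).\tag{4}$$

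Put $\pi_a=1-1/w(a)$. We have $w(a+a')=w(a)w(a')-(1-q)(w(a)-1)(w(a')-1)$. So
$$\rho(A,e)=\frac{\mu^h(A+e)}{\mu^h(A)}=\begin{cases}\beta\big(1-(1-q)\pi_a\pi_{a'}\big)&\text{if $e$ joins distinct clusters of sizes }a,a',\\ q\beta&\text{otherwise.}\end{cases}\tag{5}$$
The measure $\mu^h$ is admissible. Property 3 follows from the Brändén–Huh theorem on $\widehat G$, with the ghost variables fixed at $h$.

**Step 2: local rates.** Fix an integer $R\ge2$. Define $b(A,e)$ by (5), with $\pi_a$ replaced by $1$ whenever $a\ge R$. Then
$$0\le b\le\rho,\qquad \rho-b\le\frac{2\beta}{hR}.$$
If both endpoints of $e$ lie in clusters of size at least $R$, then $b(A,e)=q\beta$ *whether or not these clusters coincide*. Thus $b(A,e)$ is determined by the edges *near* $e$, meaning those with an endpoint within distance $R$ of an endpoint of $e$.

Run the continuous-time chain, started from $\varnothing$, in which each open edge closes at rate $1$ and each closed edge $e$ opens at rate $b(A,e)$. It stays in the support $\Omega$ of $\mu^h$.

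The chain is irreducible on $\Omega$. This is clear for $q>0$. For $q=0$, every forest can be built by repeatedly adding an edge with an isolated endpoint, and such an edge has $b>0$. So the law $\nu_t$ at time $t>0$ has support $\Omega$.

**Step 3: entropy decay.** Write $x=x(A,e)=\nu_t(A+e)/\nu_t(A)$. The forward equation gives
$$\frac d{dt}\mathrm{KL}(\nu_t\|\mu^h)=-\sum_{(A,e)}\nu_t(A)\,(x-b)\log\frac x\rho .$$
Since $b\le\rho$, we have $\Psi(b,\rho)\le\rho-b$, and hence
$$(x-b)\log\frac x\rho=\Psi(x,\rho)+\Psi(b,x)-\Psi(b,\rho)\ge\Psi(x,\rho)-(\rho-b).$$
By Lemma 6,
$$\frac d{dt}\mathrm{KL}(\nu_t\|\mu^h)\le-\mathrm{KL}(\nu_t\|\mu^h)+\frac{2\beta|E|}{hR}.$$
The initial entropy is $-\log\mu^h(\varnothing)\le\beta|E|$. Integrating up to time $\tau$ and using (4),
$$\mathrm{KL}(\nu_\tau\|\mu_G)\le\Big(h+\beta De^{-\tau}+\frac{\beta D}{hR}\Big)|V| .$$
Choose $h$ small, and then $R$ and $\tau$ large. By (3), $d_W(\nu_\tau,\mu_G)\le\varepsilon|V|/2$. These choices do not depend on $G$.

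**Step 4: finite range.** Give each edge a Poisson clock of rate $1+\beta$ on $[0,\tau]$. Give each ring an independent uniform mark $u\in[0,1+\beta]$. At a ring, an open edge closes if $u>\beta$, and a closed edge opens if $u<b(A,e)$. This realizes the chain.

At most $M=M(D,R)$ edges are near any edge, including the edge itself. A *dependency sequence* of length $j$ from $e$ is a sequence of $j$ rings at decreasing times, the first on $e$ and each later one on an edge near the previous one. The expected number of such sequences is at most $(M(1+\beta)\tau)^j/j!$. Fix $j$ so that this is at most $\varepsilon/D$.

The labelled neighbourhood of $e$ of radius $j(R+2)$ determines whether such a sequence exists. If none exists, it also determines the state of $e$ at time $\tau$, by tracing the updates backwards. Output that state if there is no such sequence, and output "closed" otherwise.

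This is a local rule. Its output differs from the chain on at most $\varepsilon|E|/D\le\varepsilon|V|/2$ edges in expectation. ∎

## 4. Convergence and uniqueness

Each edge lies in the $\ell$-balls of at most $M_\ell=(D+1)^\ell$ vertices. So, on a finite graph with a uniform root,
$$\mathbb E\|\nu-\nu'\|_\ell\le M_\ell\,d_W(\nu,\nu')/|V|.\tag{6}$$

**Proof of Theorem 1.** For each $i\ge1$, fix a rule from Theorem 2 with $\varepsilon=2^{-i}$. Let $\nu^{(i)}_H$ be its output law on a graph $H$, finite or infinite. Define $\mathbb W_H$ as the weak limit of $\nu_H^{(i)}$ whenever this limit exists. The definition is measurable, commutes with isomorphisms, and involves no root or approximating sequence.

By (6),
$$\mathbb E\|\nu^{(i)}_{G_n}-\mu_{G_n}\|_\ell\le M_\ell2^{-i}.\tag{7}$$
Each rule has finite radius, so $\mathbb E\|\nu^{(i)}_{G_n}-\nu^{(i)}_G\|_\ell\to0$ as $n\to\infty$. Hence
$$\mathbb E\|\nu^{(i)}_G-\nu^{(i+1)}_G\|_\ell\le2M_\ell2^{-i}.$$
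This is summable in $i$. So $\mathbb W_G$ exists almost surely, and $\mathbb E\|\nu_G^{(i)}-\mathbb W_G\|_\ell\le4M_\ell2^{-i}$. Together with (7), this gives $\limsup_n\mathbb E\|\mu_{G_n}-\mathbb W_G\|_\ell\le5M_\ell2^{-i}$ for every $i$, which proves convergence.

(a) The function $F(A)=\sum_vf(G_n,v,A)$ is $C_f$-Lipschitz, with $C_f$ independent of $n$. Its mean divided by $|V_n|$ converges by the above, and its variance is $O(|V_n|)$ by Lemma 7. The same lemma and Cauchy–Schwarz give
$$|\partial_\beta\mathbb EF(A_n)|=\beta^{-1}|\operatorname{Cov}(F(A_n),|A_n|)|\le C_fD|V_n|.$$
So the limit is Lipschitz in $\beta$.

(b) Let $\mathbb E_s$ denote expectation at fugacity $s$. We have $\log Z_{G_n}=\int_0^\beta s^{-1}\mathbb E_s|A_n|\,ds$, and the integrand is at most $|E_n|$ by (1). By (a) and dominated convergence, $|V_n|^{-1}\log Z_{G_n}$ converges to a limit determined by the law of $(G,o)$. Now
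$$\operatorname{Tutte}_{G_n}(1+1/\beta,\,1+q\beta)=\beta^{-\operatorname{rank}(E_n)}Z_{G_n}.$$
Also $1-\operatorname{rank}(E_n)/|V_n|$ is the expected reciprocal size of the component of $o_n$ in $G_n$, which converges to $\mathbb E[1/|V(G)|]$. This proves (b) for $x>1$.

The Tutte polynomial has nonnegative coefficients and degree at most $|V_n|$ in $x$. Thus
$$\operatorname{Tutte}_{G_n}(1,y)\le\operatorname{Tutte}_{G_n}(x,y)\le x^{|V_n|}\operatorname{Tutte}_{G_n}(1,y).$$
Letting $x\downarrow1$ proves the case $x=1$. ∎

The principle that concentration forces uniqueness of invariant Gibbs measures appears, for spin systems, in [CR].

**Proof of Theorem 3.** Take finite sets $\Lambda_n$ with $|\partial\Lambda_n|/|\Lambda_n|\to0$. Then $G_n=G[\Lambda_n]$ converges to $G$, and we identify balls using elements of $\Gamma$. So $\mathbb W_G$ is defined and is invariant under all automorphisms.

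It is also a Gibbs measure. Indeed, in a finite graph that agrees with $G$ around $\Lambda$, conditioning on the edges outside $G[\Lambda]$ gives some $\mu_\Lambda^\xi$, and the set of mixtures of these measures is closed.

The measure $\mu^\xi_{\Lambda_n}$ is proportional to $u\,\mu_{G_n}$, where $u(A)\in[0,1]$ is $q$ raised to the increase in cycle rank caused by the identifications. We have $u(A)=1$ if every edge touching $\partial\Lambda_n$ is closed. Hence $\mathbb E_{\mu_{G_n}}u\ge(1+\beta)^{-D|\partial\Lambda_n|}$, and
$$\mu^\xi_{\Lambda_n}\le e^{\beta D|\partial\Lambda_n|}\mu_{G_n}\qquad\text{for every }\xi .$$
The same bound holds for the marginal $\nu_n$ on $G_n$ of any Gibbs measure $\nu$. So $\mathrm{KL}(\nu_n\|\mu_{G_n})=o(|\Lambda_n|)$. By (3), (6) and Theorem 1, $\mathbb E\|\nu_n-\mathbb W_G\|_\ell\to0$.

Suppose $\nu$ is $\Gamma$-invariant. Whenever the $\ell$-ball of $G$ about $o_n$ lies in $\Lambda_n$, the marginal of $\nu_n$ on it is identified with the marginal of $\nu$ on $B_\ell(o)$. Thus $\|\nu-\mathbb W_G\|_\ell=0$ for all $\ell$.

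The statement about tori is Theorem 1 for a sequence of transitive graphs. ∎

## 5. Structure of the limit

Call a cluster *large* if it has at least $R$ vertices. Let $Y_R(A)$ be the number of edges joining two distinct large clusters of $A$. The key estimate is that such edges are rare on every graph.

**Lemma 8.** *For every finite $G$ with degrees at most $D$ and every $R\ge2$,*
$$\mathbb E_{\mu_G}Y_R\le\delta_R|V|,\qquad\delta_R=\frac2\beta\bigg(\frac1{\sqrt R}+\sqrt{\frac{\beta D}{\log R}}\bigg).$$

*Proof.* Put $N=|V|$. Call $e\in A$ a *large bridge* if it joins two distinct large clusters of $A-e$. Let $Q(A)$ be the number of large bridges. By (1), $\mathbb EQ=\beta\,\mathbb EY_R$.

Define
$$u_A(v)=\sum_{f\text{ a bridge of }K_v(A)}\frac1{|K_v(A-f)|},\qquad X(A)=\sum_{e\in A}\sum_{v\in e}u_{A-e}(v).$$
Each bridge contributes exactly $2$ to $\sum_vu_A(v)$, so this sum is at most $2N$. By (1),
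$$\mathbb EX\le\beta\,\mathbb E\sum_{e\notin A}\sum_{v\in e}u_A(v)\le2\beta DN.\tag{8}$$

We now bound $X$ from below in terms of $Q$. Contract all open edges that are not large bridges. The large bridges then form a forest whose nodes are disjoint sets of vertices. Each leaf contains at least $R$ vertices, so there are at most $N/R$ leaves. The edges of this forest therefore split into at most $2N/R$ maximal paths whose internal nodes have degree two. Orient each path.

Let $P_j$ be the set of pairs $(e,f)$ of edges on a common path, with $f$ exactly $j$ steps after $e$. Then $|P_j|\ge Q-2jN/R$. Let $m(e,f)$ be the number of vertices in the $j$ nodes between $e$ and $f$. Each node is counted for at most $j$ pairs in $P_j$, so $\sum_{P_j}m(e,f)\le jN$.

If $v$ is the forward endpoint of $e$, then $f$ is a bridge of $K_v(A-e)$, and $|K_v(A-e-f)|=m(e,f)$. By Cauchy–Schwarz,
$$X\ge\sum_{1\le j\le\sqrt R}\ \sum_{(e,f)\in P_j}\frac1{m(e,f)}\ge\sum_{1\le j\le\sqrt R}\frac{|P_j|^2}{jN}\ge\frac{\log R}{2N}\Big(Q-\frac{2N}{\sqrt R}\Big)_+^2 .$$
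Combine this with (8) and Jensen's inequality. ∎

Since $(G,o,\omega)$ is a local limit of uniformly rooted finite marked graphs, it satisfies the mass-transport principle [AL]. That is, for any nonnegative isomorphism-invariant transport, the root sends and receives the same expected mass. In particular, a property that holds almost surely at the root holds almost surely at every vertex.

**Proof of Theorem 4(a).** For $R\le\infty$, set $\rho_R(\omega,e)=\beta$ if the endpoints of $e$ lie in distinct clusters of $\omega\setminus e$, at least one of size less than $R$. Otherwise set $\rho_R(\omega,e)=q\beta$. For finite $R$ this depends on finitely many edges, and $\rho_R\to\rho_\infty$ pointwise. Put
$$\Delta_R(\nu,e)=\sup_F\Big|\int F(\omega)\big(\mathbf 1_{e\in\omega}-\rho_R(\omega,e)\mathbf 1_{e\notin\omega}\big)\,d\nu\Big|,$$
where $|F|\le1$ and $F$ depends on finitely many edges other than $e$.

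By (1), $\Delta_R(\mu_{G_n},e)$ is at most $\beta$ times the probability that $e$ is counted by $Y_R$. Lemma 8 gives
$$\mathbb E\sum_{e\ni o_n}\Delta_R(\mu_{G_n},e)\le2\beta\delta_R .$$
Pass to a subsequence along which the convergence in Theorem 1 is almost sure for all $\ell$. For finite $R$, $\Delta_R$ is lower semicontinuous under weak convergence. So Fatou's lemma gives the same bound for $\mathbb W_G$.

By dominated convergence, $\Delta_\infty\le\liminf_R\Delta_R$. A second use of Fatou's lemma gives $\Delta_\infty(\mathbb W_G,e)=0$ almost surely for every edge at the root, and hence for every edge. This is (a).

**Proof of (b).** Let $q=0$. By (a), no open edge lies on an open cycle or on a bi-infinite open path. So $\omega$ is a forest whose infinite trees are one-ended.

For $v$ in an infinite tree, let its *past* be the set of vertices whose ray to infinity contains $v$. The past is finite. Let each vertex of an infinite tree send unit mass to the first vertex on its ray whose past has size at least $m$. A vertex receives mass only from itself and from those pasts of its children that have size less than $m$. So it receives at most $Dm$. By mass transport,
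$$\mathbb P(|K_o|=\infty,\ |\operatorname{past}(o)|\ge m)\ge\frac\theta{Dm}.$$

On this event, some open edge $e\ni o$ satisfies $m\le|K_o(\omega\setminus e)|<\infty$. For each $e\ni o$, part (a) gives
$$\mathbb W_G\big(e\in\omega,\ m\le|K_o(\omega\setminus e)|<\infty\big)\le\beta\,\mathbb W_G\big(m\le|K_o(\omega)|<\infty\big).$$
Sum over the at most $D$ edges at $o$ and take expectations.

**Proof of (c).** Let $\partial_EK$ be the set of edges with exactly one endpoint in $K$. In a finite graph, $\sum_v|\partial_EK_v|/|K_v|$ is twice the number of edges joining distinct clusters. By (1), its expectation is $2/\beta$ times the expected number of open bridges, so it is at most $2|V|/\beta$.

Restrict the sum to clusters of size less than $R$, which makes the summand local. Letting $n\to\infty$ and then $R\to\infty$ gives $\iota(1-\theta)\le2/\beta$.

**Proof of (d).** Let $Y_{R,L}(A)$ be the number of pairs $(x,y)$ at distance at most $L$ that lie in distinct large clusters. We claim that
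$$\mathbb EY_{R,L}\le C(D,L,\beta)\,\mathbb EY_R.\tag{9}$$

Given such a pair, fix a geodesic $x=x_0,x_1,\dots$ to $y$. Let $x_i$ be its first vertex in a large cluster other than $K_x$. Go through the edges from $x_0$ to $x_{i-1}$ in order, opening each one that joins distinct current clusters. The resulting set $A'$ has $\mu_{G_n}(A')\ge\min(1,\beta)^L\mu_{G_n}(A)$, and the edge $x_{i-1}x_i$ is counted by $Y_R(A')$. Given $A'$ and this edge, the number of possible triples $(A,x,y)$ is bounded in terms of $D$ and $L$. This proves (9).

Put $N=|V_n|$, fix $\varepsilon>0$, and let $S_R$ be the number of vertices in large clusters. Suppose $S_R-C_1\ge2\varepsilon N$. List the large clusters by decreasing size and assign them alternately to two families. Each family covers at least $\varepsilon N$ vertices.

By expansion, a set of size between $\varepsilon N$ and $(1-\varepsilon/2)N$ has at least $\iota\varepsilon N/(2D)$ outside neighbours. With $L=\lceil2D/(\iota\varepsilon)\rceil$, the $L$-neighbourhood of the first family therefore misses at most $\varepsilon N/2$ vertices. So $Y_{R,L}\ge\varepsilon N/2$. By (9), Lemma 8 and Markov's inequality,
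$$\mathbb P(S_R-C_1\ge2\varepsilon N)\le C(D,\beta,\iota,\varepsilon)\,\delta_R .$$

Also $C_1+C_2\le S_R+2R$. By Theorem 1(a), $S_R/N$ converges in probability to $\mathbb P(|K_o|\ge R)$, which decreases to $\theta$. Let $n\to\infty$, then $R\to\infty$, then $\varepsilon\to0$. ∎

## 6. Trees

Concave recursions on trees are a standard tool; see [L2, AB]. For $q=0$ the recursion below is Lyons' conductance recursion [L2]. The hidden Markov description follows [RX].

### Proof of Theorem 5(a)

**The recursion.** We now let each vertex have its own ghost weight in $[0,\infty]$. Weight $0$ means no ghost edge, and weight $\infty$ means that the vertex is identified with $\mathfrak g$. Two replacements preserve the marginal law of all other edges, as one checks by summing over the four states of the two edges involved.

* Parallel edges of weights $a,a'$ become one edge of weight $a\oplus a'=a+a'+qaa'$.
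* Edges of weights $\beta,c$ in series become one edge of weight $g(c)$.

Consider a finite subtree containing $o$, in which every vertex is of one of two kinds. An *interior* vertex keeps all its children and has ghost weight $h\ge0$. A *terminal* vertex keeps none and has an arbitrary ghost weight $c_v$. For interior vertices, define
$$c_v=h\oplus\bigoplus_{w\leftarrow v}g(c_w).\tag{10}$$

Suppose all vertices of $B_\ell(o)$ are interior, and apply the replacements from the bottom up. The marginal on the edges of $B_\ell(o)$ is then that of the model on $B_\ell(o)$ with ghost weight $h$ at depths less than $\ell$ and $c_v$ at depth $\ell$. Call this marginal $\mathsf M_\ell(h,c)$. It is continuous in $h$ and these finitely many $c_v$.

The recursion (10) is monotone. Started from $\infty$ at depth $r$, its values decrease as $r\to\infty$ to a finite solution $\overline c^{\,h}$ on $T$. Started from $0$, they increase to a solution $\underline c^{\,h}$. Call a nonnegative function a *subsolution* if it satisfies (10) with $\le$. Induction from depth $r$ shows that
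$$\text{every subsolution is at most }\overline c^{\,h}.\tag{11}$$
As $h\downarrow0$, $\overline c^{\,h}$ decreases to a solution for $h=0$ that is at least $\overline c^{\,0}$. By (11), this limit equals $\overline c^{\,0}$.

**Existence.** The wired measure on a finite connected set $\Lambda\ni o$ corresponds to $h=0$, with the outside neighbours of $\Lambda$ as terminals of weight $\infty$. If $B_r(o)\subseteq\Lambda$, the resulting values in $B_r(o)$ lie between $\overline c^{\,0}$ and the values started from $\infty$ at depth $r$. So along every exhaustion the marginal on $B_\ell(o)$ converges to $\mathsf M_\ell(0,\overline c^{\,0})$. This defines $\mu_T^{\rm w}$.

**Uniqueness of the solution for $h>0$.** Suppose degrees are at most $D$. Let $\lambda(c)=q^{-1}\log(1+qc)$, with $\lambda(c)=c$ if $q=0$. In the variables $x_v=\lambda(c_v)$, (10) becomes
$$x_v=\lambda(h)+\sum_{w\leftarrow v}\varphi(x_w),\qquad\varphi=\lambda\circ g\circ\lambda^{-1}.$$
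Here $\varphi(0)=0$, $\varphi\le\beta$, and
$$\varphi'(\lambda(c))=\frac{\beta(1+\beta)}{1+\beta+c}\cdot\frac{1+qc}{1+\beta+(1+q\beta)c}.$$
Both factors are positive and nonincreasing in $c$, the second because $q\le1$. So $\varphi$ is increasing and concave.

All solutions lie in $[\lambda(h),\lambda(h)+\beta D]$. Let $\kappa=\sup_v\overline x_v/\underline x_v\in[1,\infty)$. Concavity gives $\overline x_v\le\kappa\underline x_v-(\kappa-1)\lambda(h)$. Dividing by $\underline x_v$ and taking the supremum,
$$\kappa\le\kappa-\frac{(\kappa-1)\lambda(h)}{\lambda(h)+\beta D}.$$
Thus $\kappa=1$ and $\overline c^{\,h}=\underline c^{\,h}$. By monotonicity, the values started from depth $r$ converge to $\overline c^{\,h}$ at each vertex, uniformly in the terminal weights.

**Identification with $\mathbb W_G$.** Suppose $G_n\to(G,o)$ and $G$ is almost surely a tree. Fix $h\in(0,1]$, $r>\ell$ and $R$. With probability tending to one, $B_{r+R}(o_n)$ is a tree. Fix a root for which this holds.

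Sample $\widehat A$ on $\widehat G_n$ as in Section 3. Let $J$ be the set of edges, ghost edges included, that touch a vertex at depth less than $r$. Call $\widehat A\setminus J$ *bad* if it connects two vertices at depth $r$ to each other but not to $\mathfrak g$. A connecting path must leave $B_{r+R}(o_n)$, so it has at least $R$ vertices.

Given $\widehat A\setminus J$, all edges of $J$ are closed with probability at least $(2+\beta)^{-|J|}$. If this happens and $\widehat A\setminus J$ is bad, some vertex at depth $r$ lies in a large cluster of $\widehat A\cap E_n$ with no open ghost edge. For a given vertex, that event has probability at most $1/(hR)$. Hence
$$\mathbb P(\text{bad})\le\frac{C(r,D,\beta)}{hR}.$$

Given a value of $\widehat A\setminus J$ that is not bad, $\widehat A\cap J$ follows the tree model with terminal weights in $\{0,\infty\}$ at depth $r$. Let $n\to\infty$, then $R\to\infty$, then $r\to\infty$. The uniqueness just proved gives
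$$\lim_{n\to\infty}\mathbb E\|\mu^h_{G_n}-\mathsf M_\ell(h,\overline c^{\,h})\|_\ell=0 .$$
By (4), (3) and (6), $\mathbb E\|\mu_{G_n}^h-\mu_{G_n}\|_\ell\le M_\ell(1+\beta D)\sqrt h$. Letting $h\downarrow0$ shows that $\mathbb W_G$ has marginals $\mathsf M_\ell(0,\overline c^{\,0})$. So $\mathbb W_G=\mu_G^{\rm w}$. ∎

### Proof of Theorem 5(b)

Now $q=0$ and $c=\overline c^{\,0}$. In the finite model defining $\mathsf M_\ell(0,c)$, let $\sigma_v$ indicate that $v$ is connected to $\mathfrak g$ within its own subtree. We claim that, among forests on this subtree, the total weights of $\{\sigma_v=1\}$ and $\{\sigma_v=0\}$ have ratio $c_v$. This is clear at depth $\ell$.

Assume the claim for the children of $v$. For a child $w$, the four possibilities have the following relative weights.

| edge $vw$ | closed | closed | open | open |
|---|---|---|---|---|
| $\sigma_w$ | $0$ | $1$ | $0$ | $1$ |
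| weight | $1$ | $c_w$ | $\beta$ | $\beta c_w$ |

The only constraint is that at most one child is of the fourth type, and $\sigma_v=1$ exactly when there is one. Dividing the weights by $1+\beta+c_w$ shows that the ratio at $v$ is $\sum_{w\leftarrow v}g(c_w)=c_v$, as claimed.

The table also shows how to sample the model downwards from the root. We have $\mathbb P(\sigma_o=1)=c_o/(1+c_o)$. If $\sigma_v=1$, one child $w$ is chosen to be of the fourth type, with probability $g(c_w)/c_v$. All remaining children, and all children when $\sigma_v=0$, independently take the first three types with probabilities proportional to $1,c_w,\beta$.

In the procedure of the theorem, set $\sigma_v=1$ if $v$ lies on $\gamma(u)$ for some $u\in U$. A child $w$ that is not reached by such a ray from its parent has an open parent edge and $\sigma_w=0$ with probability $p_w$. It has a closed parent edge and $\sigma_w=1$ with probability
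$$(1-p_w)\frac{c_w}{1+c_w}=\frac{c_w}{1+\beta+c_w}.$$
So the initial laws and the transition probabilities agree, for every $\ell$. ∎

### Proof of Theorem 5(c)

**A comparison with percolation.** Let $\psi_s(x)=-\log(1-s+se^{-x})$. The function $\psi_p$ is bounded and strictly concave, with $\psi_p(0)=0$, $\psi_p'(0)=p$ and $\psi_p''(0)<0$. So $x^{-1}(px/\psi_p(x)-1)$ is continuous and positive on $(0,\infty)$, with positive limits at both ends. Let $a>0$ be its infimum. By convexity in $s$,
$$\psi_s(x)\le\frac sp\,\psi_p(x)\le\frac{sx}{1+ax}\qquad(0\le s\le p).$$

Consider independent percolation in which the parent edge of $w$ is open with probability $s_w\le p$. Let $e^{-x_v}>0$ be the probability that there is no infinite downward open path from $v$. Then $x_v=\sum_{w\leftarrow v}\psi_{s_w}(x_w)$. So $u_v=ax_v/(1-p)$ satisfies
$$u_v\le\sum_{w\leftarrow v}\frac{s_wu_w}{1+(1-p)u_w}.\tag{12}$$
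In particular, $u$ is a subsolution of (10) with $q=h=0$, and $u\le c$ by (11).

**The threshold.** Take $s_w=p$. If Bernoulli$(p)$ percolation has an infinite cluster with positive probability, then $c_o\ge u_o>0$. Conversely, if $c_o>0$, then $\omega$ contains $\gamma(o)$ with positive probability. By (1), $\omega$ is stochastically dominated by Bernoulli$(p)$ percolation, which therefore percolates too. If $c_o=0$, the recursion forces $c\equiv0$, and $\omega$ is Bernoulli$(p)$ percolation.

**$\omega_0$ does not percolate.** Take $s_w=p_w=p/(1+(1-p)c_w)$. Let $\kappa\in[0,1]$ be the least constant with $u\le\kappa c$. If $\kappa>0$, substituting $c_w\ge u_w/\kappa$ in (12) gives
$$u_v\le\sum_{w\leftarrow v}\frac{pu_w}{1+(1-p)(1+1/\kappa)u_w}.$$
So $(1+1/\kappa)u$ is a subsolution, and (11) gives $u\le\frac\kappa{1+\kappa}c$. This contradicts the minimality of $\kappa$. Hence $u\equiv0$.

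**One end.** Suppose a downward open path uses an edge $vw$ that is on none of the rays $\gamma(z)$, $z\in U$. Then $vw\in\omega_0$ and $\sigma_w=0$. By induction the rest of the path lies in $\omega_0$, so the path is finite. Thus there is an infinite downward open path from $v$ only if $\sigma_v=1$, and then it is $\gamma(v)$. Applied to the top vertex of each cluster, this proves one-endedness. It also gives $\mathbb P(|K_o|=\infty)=c_o/(1+c_o)$.

**Criticality.** Suppose $c_o>0$ and degrees are at most $D$. We use the second-moment method of [L1]. Let $|v|$ be the depth of $v$, and let $P_v$ be the product of the $p_w$ along the path from $o$ to $v$. Since $g(c_w)=p_wc_w$,
$$\vartheta_v:=\mathbb P(v\in\gamma(o))=\frac{c_v}{c_o}P_v\le\frac{\beta D}{c_o}P_v .$$
For percolation with parameters $tp_w$, put $X_n=\sum_{|v|=n}\vartheta_v\mathbf 1_{o\leftrightarrow v}/(t^nP_v)$. Then $\mathbb EX_n=1$. Grouping pairs of vertices by their last common ancestor $z$,
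$$\mathbb EX_n^2\le\sum_z\frac{\vartheta_z^2}{t^{|z|}P_z}\le\frac{\beta D}{c_o}\sum_{j\ge0}t^{-j}<\infty .$$
So $\inf_n\mathbb P(X_n>0)>0$, and the cluster of $o$ is infinite with positive probability. ∎
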